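\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbN}{{\mathbb N}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\al}{{\alpha}}
\newcommand{\la}{{\lambda}}
\newcommand{\ka}{{\kappa}}
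\newcommand{\del}{{\delta}}
\newcommand{\gam}{{\gamma}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mes}{mes}

\title{Anderson localization for random multiplicative potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a Rademacher or Steinhaus random multiplicative function and let $H$ be the Schr\"odinger operator on $\ell^2(\bbN)$ with the potential $\la\re f(n)$, $\la\neq0$. We prove that with probability one $H$ has pure point spectrum and is dynamically localized, and that its transfer matrices have a positive upper Lyapunov exponent at every energy. We identify this exponent and show that it is the exact decay rate of every eigenfunction. The signs at the primes may have any bias, so the results apply to the M\"obius function after its sign at each prime is reversed with an arbitrarily small probability. Unlike in the Anderson model, each of the underlying random variables enters the potential on a set of positive density.
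\end{abstract}

\section{Introduction}\label{sec1}

It has been known since the 1980s that the operator $(H\psi)(n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n)$ with a bounded nondegenerate i.i.d.\ potential $V$ has, almost surely, pure point spectrum and exponentially decaying eigenfunctions. For singular distributions, such as random signs, this was proved in \cite{CKM} and by another method in \cite{SVW}. Shorter proofs based on large deviations for products of random matrices were given in \cite{BDF,JZ,GK1}, and in \cite{GK2} the result was extended to independent potentials which are not identically distributed.

Much less is known when the signs come from arithmetic. Answering a question of Sarnak, Bourgain \cite{Bo} proved that for $V=\la\mu$, where $\mu$ is the M\"obius function, the upper Lyapunov exponent is positive at Lebesgue almost every energy. This excludes absolutely continuous spectrum. It gives no information on the null set of energies which carries the spectral measure, and so it leaves the localization problem open. As far as we know, the problem has been open also for the standard probabilistic model of $\mu$, the random multiplicative function of Wintner \cite{Wi}, whose values at the primes are independent random signs.

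Here we solve it for Wintner's model and for its completely multiplicative Rademacher and Steinhaus versions, at every nonzero coupling. We show that almost surely the spectrum is pure point and wave packets stay localized for all time. No energy is excluded, and there is no averaging over the boundary condition. The upper Lyapunov exponent is positive at all energies simultaneously. It equals the exponent of an explicit stationary model, and every eigenfunction decays at exactly this rate.

On windows of a fixed length a random completely multiplicative function has the statistics of an independent sequence (see \cite{Fi,Na}), but localization is not determined by such statistics. On long ranges the dependence is strong, and the methods quoted above do not apply as they stand. The first $N$ values of the potential depend on only about $N/\ln N$ random variables. For completely multiplicative random signs they are all equal with probability $e^{-O(N/\ln N)}$, so the usual exponential large deviation bounds are false. Distant intervals are not independent, since the potential near $2n$ repeats a part of the potential near $n$. Finally, a change at one prime moves the potential at infinitely many sites and in both directions, which prevents the usual spectral averaging.

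\section{Preliminaries and main results}\label{sec2}

\subsection{Lyapunov exponents}
Let $\xi_p$ be i.i.d.\ random variables indexed by the primes. We work under the following

\begin{assumption}\label{ass}\hfill
\begin{enumerate}
\item[(i)] Either $\xi_p$ is uniform on the unit circle, or it takes the two values $\pm1$, each with positive probability.
\item[(ii)] Either $f$ is the completely multiplicative function with $f(p)=\xi_p$, or $f(n)=\mu^2(n)\prod_{p|n}\xi_p$.
\item[(iii)] $V(n)=\la\re f(n)$, where $\la\in\bbR\setminus\{0\}$.
\end{enumerate}
\end{assumption}

For an energy $E\in\bbR$ and an interval of integers $I=(a,b]$ put
\[
A_n(E)=\begin{pmatrix}E-V(n)&-1\\1&0\end{pmatrix},\qquad M_I=A_b\cdots A_{a+1},\qquad \Pi_n=M_{(0,n]}.
\]
If $\psi$ solves
\begin{equation}\label{2.1}
\psi(n+1)+\psi(n-1)+V(n)\psi(n)=E\psi(n),\qquad n\geq1,
\end{equation}
then the vectors $\Psi(n)=(\psi(n+1),\psi(n))^T$ satisfy $\Psi(b)=M_{(a,b]}\Psi(a)$. We write $|u|$ for the Euclidean norm of a vector and $\|g\|$ for the Hilbert--Schmidt norm of a matrix. The latter is submultiplicative, $\|g^{-1}\|=\|g\|>1$ on $SL_2(\bbR)$, and $|gu|\geq\|g\|/\sqrt2$ for some unit vector $u$.

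The stationary model is $V^*(n)=\la\eta_n\re\zeta_n$. Here the $\zeta_n$ are i.i.d.\ and uniform on the circle or on $\{\pm1\}$, according to the case in (i). If $f$ is completely multiplicative then $\eta_n\equiv1$. Otherwise $(\eta_n)$ is the stationary $0$--$1$ sequence, independent of $(\zeta_n)$, in which the probability of each finite pattern is its asymptotic frequency in $(\mu^2(n))$. These frequencies exist by Mirsky's theorem \cite{Mi}. Let $\Pi_h^*$ be built from $V^*$ in place of $V$. By subadditivity we may define
\begin{equation}\label{2.2}
L_h(E)=\frac1h\bbE\ln\|\Pi^*_h(E)\|,\qquad L(E)=\lim_{h\to\infty}L_h(E)=\inf_hL_h(E).
\end{equation}
Thus for completely multiplicative random signs, whatever their bias, $L$ is the Lyapunov exponent of the symmetric Anderson--Bernoulli model.

\begin{theorem}\label{thmA}
Under Assumption \ref{ass} the function $L$ has a positive lower bound on each compact set, and with probability one
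\begin{equation}\label{2.3}
\limsup_{n\to\infty}\frac1n\ln\|\Pi_n(E)\|=L(E)\qquad\text{for every }E\in\bbR .
\end{equation}
With probability one the limit exists outside a set of energies of Hausdorff dimension zero. For each fixed $E$ it exists with probability one.
\end{theorem}

For i.i.d.\ matrices depending on a parameter, statements of this kind were obtained in \cite{GK1}.

\subsection{Localization}
Let $H$ be the operator on $\ell^2(\bbN)$, $\bbN=\{1,2,\dots\}$, given by the left hand side of (\ref{2.1}) with $\psi(0)=0$. Denote the standard basis by $e_1,e_2,\dots$

\begin{theorem}\label{thmB}
Under Assumption \ref{ass} the following holds with probability one.
\begin{enumerate}
\item[(i)] $H$ has pure point spectrum, and every eigenfunction $\psi$, with eigenvalue $E$, satisfies
\begin{equation}\label{2.4}
\lim_{n\to\infty}\frac1n\ln\big(|\psi(n)|+|\psi(n+1)|\big)=-L(E)<0 .
\end{equation}
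\item[(ii)] For every $a\in\bbN$ and $0<\beta<1$ there is a finite random constant $C_{a,\beta}$ such that
\begin{equation}\label{2.5}
\sup_{t\in\bbR}|\langle e_n,e^{-itH}e_a\rangle|\leq C_{a,\beta}\exp(-n^\beta),\qquad n\geq1 .
\end{equation}
\end{enumerate}
\end{theorem}

The proofs occupy Sections \ref{sec3}--\ref{sec7} and have three ingredients. First, a prime which exceeds the length of an interval divides at most one of its points. Conditioning on the remaining primes, as is usual for random multiplicative functions (see, for instance, \cite{CS}), leaves a sparse set of independent sites in a frozen background, similar to the free sites of \cite{BK}. We locate these sites with the help of \cite{Hu} and \cite{MR}, and we use the frozen primes to show that the background is nondegenerate at all energies. Second, large deviation bounds for such partially frozen products follow from a spectral gap in a unitary representation of $SL_2(\bbR)$, a device used in \cite{SVW} and \cite{Go}. Third, the intervals are joined by a form of the avalanche principle of \cite{GS}, as was done for other long-range dependent products in \cite{KS}.

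To treat all energies at once we eliminate double resonances, in the spirit of \cite{BS,JZ}. An energy which is exceptional at a scale $m$ is determined very precisely by the primes up to $4m$. At a slightly larger power of $m$ all these primes are frozen, and so the energy can be regarded as fixed.

\subsection{Notation}
Fix $0<\al\leq1/100$ and $\cI=[-E_0,E_0]$ with $E_0\geq2+|\la|$. This interval contains the spectra of $H$ and of its restrictions to intervals. All energies below lie in $\cI$, so that $\|A_n\|\leq K:=E_0+|\la|+2$. The constants $c,C>0$ may depend on $\al$, $E_0$, $\la$ and the law of $\xi_p$, but not on the parameter $\ve$ which appears later. The threshold implicit in ``large $N$'' may depend on all fixed parameters.

The letters $N$ and $m$ denote powers of $2$, and $\Lambda_N=(N,4N]$. At the scale $N$ a prime $p$ is called \emph{small} if $p\leq z:=\frac12\ln N$ and \emph{large} if $p>N^{1-\al}$. Let $\cG_N$ be the $\sigma$-algebra generated by the $\xi_p$ with $p$ small, and $\cF_N$ the one generated by the $\xi_p$ with $p$ not large. An event is \emph{negligible} if its probability is $O(N^{-A})$ for every $A$.

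We call the laws of $\pm\la\re\xi_p$ \emph{admissible}. If $n$ is squarefree and $p|n$, then the conditional law of $V(n)$ given all $\xi_q$, $q\neq p$, is admissible. There is $\del_0\in(0,1)$ such that every $v$ with an admissible law satisfies
\begin{equation}\label{2.6}
\bbP\{|v-t|>\del_0\}\geq\del_0\qquad\text{for all }t\in\bbR .
\end{equation}

\section{Upper bound}\label{sec3}

We begin with a concentration estimate for local statistics of the potential.

\begin{lemma}\label{lem3.1}
Fix $h\geq1$ and $\ve>0$. Let $I\subset\Lambda_N$ be an interval with $|I|\geq\sqrt N$ and let $Z=\sum_{n\in I}Z_n$, where each $Z_n\in[0,1]$ is a Borel function of $V(n),\dots,V(n+h)$. Then the event $|Z-\bbE(Z|\cG_N)|>\ve|I|$ is negligible, uniformly in $I$ and in the functions $Z_n$.
\end{lemma}

\begin{proof}
A change of $\xi_p$ alters $Z$ by at most $(h+1)(|I|/p+1)$, and $Z$ depends on at most $(|I|+h)\log_2(4N+h)$ primes. Chebyshev's estimate gives $\sum_{p>z}p^{-2}\leq C/(z\ln z)$. Hence the squares of these increments, summed over the relevant primes $p>z$, add up to $O_h(|I|^2/(z\ln z))$. Apply the bounded differences inequality \cite{Mc} conditionally on $\cG_N$. It bounds the probability in question by $2\exp(-c_h\ve^2z\ln z)$ with some $c_h>0$, which is smaller than any fixed power of $1/N$ when $N$ is large.
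\end{proof}

Put $\Phi_h(n,E)=\frac1h\ln\|M_{(n,n+h]}(E)\|$. This quantity lies in $[0,\ln K]$, and for fixed $h$ it is Lipschitz in $E$, uniformly in $n$ and in the potential.

\begin{lemma}\label{lem3.2}
With probability one, for every $h$ and every $E\in\cI$,
\begin{equation}\label{3.1}
\lim_{t\to\infty}\frac1t\sum_{n\leq t}\Phi_h(n,E)=L_h(E).
\end{equation}
\end{lemma}

\begin{proof}
By equicontinuity we may fix $h$ and $E$. If $z>h$, then no prime $p>z$ divides two of the numbers $n+1,\dots,n+h$, and so $f(n+1),\dots,f(n+h)$ are independent given $\cG_N$. Suppose that $f(j)\neq0$ and that at least $r\geq1$ primes $p>z$ divide $j$ exactly once. Then the conditional law of $f(j)$ is within $|\bbE\xi_p|^r$ of the law of $\zeta_1$ in total variation, and $|\bbE\xi_p|<1$.

For each fixed $r$, all but $o(N)$ integers $j\leq4N$ have $r$ such prime factors. Indeed, by the Hardy--Ramanujan theorem almost all of them have at least $\frac12\ln\ln N$ distinct prime factors, whereas the mean number of prime factors which are small or repeated is $O(\ln\ln z)$. Together with Mirsky's theorem for the pattern of zeros this gives
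\[
\sum_{N<n\leq t}\bbE(\Phi_h(n,E)|\cG_N)=(t-N)L_h(E)+o(N)
\]
uniformly in $t\in(N,2N]$. By Lemma \ref{lem3.1} and the Borel--Cantelli lemma, almost surely the same holds without the conditional expectation. Summation over the powers of $2$ yields (\ref{3.1}).
\end{proof}

Cut an interval $I$ into blocks $(n,n+h]$ with $n\in I$ in a given residue class modulo $h$, and two end pieces of length at most $h$. Using submultiplicativity and averaging over the residue classes, we obtain
\begin{equation}\label{3.2}
\ln\|M_I(E)\|\leq\sum_{n\in I}\Phi_h(n,E)+2h\ln K .
\end{equation}
By (\ref{3.1}) and (\ref{2.2}) it follows that with probability one
\begin{equation}\label{3.3}
\limsup_{n\to\infty}\frac1n\ln\|\Pi_n(E)\|\leq L(E)\qquad\text{for every }E\in\cI .
\end{equation}

\section{Free sites}\label{sec4}

An even integer $x\in\Lambda_N$ will be called a \emph{pivot} if $x$ and $x+1$ are squarefree and $x$ has a large prime factor. For large $N$ this factor is unique.

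We use two results from number theory. By \cite{Hu}, an interval $(X,X+l]$ with $X^{2/3}\leq l\leq3X$ contains $(1+o(1))l/\ln X$ primes as $X\to\infty$. By \cite[Theorem 1]{MR}, for every $\ve>0$ there is $l_0$ with the following property. If $l_0\leq l\leq X$ and $F:\bbN\to[-1,1]$ is multiplicative, then the averages of $F$ over $[t,t+l]$ and over $[X,2X]$ differ by at most $\ve$ for all but $\ve X$ integers $t\in[X,2X]$. The number $l_0$ does not depend on $F$.

\begin{lemma}\label{lem4.1}
There is $\rho>0$, depending only on $\al$, such that the following holds.
\begin{enumerate}
\item[(a)] For large $N$, every interval $I\subset\Lambda_N$ with $|I|\geq N^{1-20\al}$ contains at least $\rho|I|$ pivots.
\item[(b)] Given $\ve>0$, if $k$ is sufficiently large and $N\geq N(k,\ve)$, then all but $\ve N$ of the intervals $I\subset\Lambda_N$ of length $k$ contain at least $\rho k$ pivots.
\end{enumerate}
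\end{lemma}

\begin{proof}
For an integer $w\geq2$ put $W=\prod_{p\leq w}p$ and $\sigma=\frac\al8\prod_{p\leq w}(1-1/p)$. By Mertens' theorem we can fix $w$ so that $1/w\leq\sigma/8$. Let $F_1$ be the indicator of the squarefree numbers coprime to $W$, and let $F_2$ be the indicator of those among them which have no large prime factor. Both functions are multiplicative. Put $F=F_1-F_2$. A point $Wn\in\Lambda_N$ is a pivot as soon as $F(n)=1$ and $Wn+1$ is squarefree.

Let $I$ be as in (a). If $a\leq N^{\al/2}$, $F_1(a)=1$ and $p$ is a prime with $Wap\in I$, then $p$ is large and $F(ap)=1$. By \cite{Hu} there are at least $|I|/(2Wa\ln N)$ such primes for each $a$. The mean value of $F_1$ is larger than $\frac12\prod_{p\leq w}(1-1/p)$. Hence for large $N$
\begin{equation}\label{4.1}
\sum_{n:\,Wn\in I}F(n)\geq\frac{|I|}{2W\ln N}\sum_{a\leq N^{\al/2}}\frac{F_1(a)}a\geq\sigma\frac{|I|}W .
\end{equation}
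The number $Wn+1$ has no prime factor $p\leq w$. So for any interval $I$ and any $Y$, the number of points $Wn\in I$ such that $p^2|Wn+1$ for some $p\leq Y$ is at most
\begin{equation}\label{4.2}
\sum_{w<p\leq Y}\Big(\frac{|I|}{Wp^2}+1\Big)\leq\frac\sigma8\frac{|I|}W+Y .
\end{equation}
Taking $Y=3\sqrt N$ we obtain (a) with $\rho=\sigma/(4W)$.

By (\ref{4.1}) the averages of $F$ over $(X,2X]$, for $X=N/W$ and for $X=2N/W$, are at least $\sigma-o(1)$. Applying \cite{MR} to $F_1$ and to $F_2$, we see that all but $\ve N/2$ intervals $I$ of length $k$ satisfy $\sum_{Wn\in I}F(n)\geq\frac34\sigma k/W$. Now use (\ref{4.2}) with $Y=\sqrt k$. It remains to discard the points $x$ for which $p^2|x+1$ with some $p>\sqrt k$. There are at most $CN/\sqrt k$ of them in $\Lambda_N$, so at most $CWN/(\sigma\sqrt k)\leq\ve N/2$ intervals of length $k$ contain more than $\sigma k/(8W)$ of them. Every remaining interval contains at least $\frac12\sigma k/W-\sqrt k\geq\rho k$ pivots.
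\end{proof}

Put $R=\lceil4/\rho\rceil$ and cut $\bbZ$ into consecutive segments of length $R$. In each segment which contains at least two pivots select two of them, $x<x'$, and call the interval $[x,x']$ a \emph{link}. The links are nonrandom and pairwise disjoint, and $x'\geq x+2$ since pivots are even.

An interval $I$ with $|I|\geq8R/\rho$ and with at least $\rho|I|$ pivots contains at least $\rho_1|I|$ links, where $\rho_1=\rho/(2R)$. Indeed, at most $2R\leq\rho|I|/4$ of its pivots lie in segments not contained in $I$, and at most $|I|/R\leq\rho|I|/4$ of the others are alone in their segments.

Independent sites separated by frozen ones need not produce any growth. For example, if the potential vanishes at every second site, then at $E=0$ the two-step matrices are triangular with diagonal entries $-1$. We therefore need a condition on the frozen part. For a link $[x,x']$ let $D(E)$ be the upper left entry of $M_{(x,x'-1]}(E)$. It depends only on the potential at the interior points of the link. Put
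\[
\del=\tfrac14\del_0K^{-R-1},\qquad\rho_2=\tfrac12\del_0\rho_1 .
\]
An interval $I\subset\Lambda_N$ is \emph{rich} if for every $E\in\cI$ it contains at least $\rho_2|I|$ links with $|D(E)|\geq\del$.

\begin{lemma}\label{lem4.2}
Let $\ve>0$ and let $k$ be fixed and sufficiently large in terms of $\ve$. Outside a negligible event, all intervals $I\subset\Lambda_N$ with $|I|\geq N^{1-20\al}$ are rich, and so are all but $\ve N$ of the intervals $I\subset\Lambda_N$ of length $k$.
\end{lemma}

\begin{proof}
We show first that for large $N$, every link and every $E\in\cI$,
\begin{equation}\label{4.3}
\bbP\{|D(E)|\geq2\del\,|\,\cG_N\}\geq\del_0 .
\end{equation}
The number $x+1$ is squarefree and exceeds $4^z\geq\prod_{p\leq z}p$. So it has a prime factor $p>z>R$, which divides no other point of the link. Condition on all $\xi_q$, $q\neq p$. Then $G=M_{(x+1,x'-1]}$ is fixed, $V(x+1)$ has an admissible law, and
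\[
D(E)=G_{11}(E-V(x+1))+G_{12},\qquad|G_{11}|+|G_{12}|\geq\|G\|^{-1}\geq K^{-R}.
\]
If $|G_{11}|\leq\frac12K^{-R-1}$ then $|D(E)|\geq\frac12K^{-R}\geq2\del$. Otherwise (\ref{2.6}) gives $|D(E)|\geq2\del$ with probability at least $\del_0$. This proves (\ref{4.3}).

The derivative of $D$ on $\cI$ is bounded by $RK^R$. Hence there is a finite set $\cN\subset\cI$, independent of $N$, such that $I$ is rich provided that for each $E\in\cN$ it contains at least $\rho_2|I|$ links with $|D(E)|\geq2\del$. If $|I|\geq N^{1-20\al}$, the conditional mean of the number of such links is at least $2\rho_2|I|$, by Lemma \ref{lem4.1}(a) and (\ref{4.3}). The first assertion follows from Lemma \ref{lem3.1} and a union bound over $I$ and $E\in\cN$.

When $z>k$, the values of $V$ in an interval of length $k$ are independent given $\cG_N$. If such an interval contains at least $\rho k$ pivots, then by (\ref{4.3}) and Hoeffding's inequality it fails to be rich with conditional probability at most $|\cN|\exp(-\del_0^2\rho_1k/2)$. In view of Lemma \ref{lem4.1}(b), for large $k$ the conditional mean of the number of intervals of length $k$ which are not rich is at most $\ve N/2$. Another application of Lemma \ref{lem3.1} completes the proof.
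\end{proof}

\section{Large deviations}\label{sec5}

The next lemma concerns independent potentials. Its first step adapts the spectral gap argument of \cite{SVW} to random sites which are not adjacent.

\begin{lemma}\label{lem5.1}
There is $\ka\in(0,1)$ with the following property. Let $M$ be the transfer matrix, at an energy $E\in\cI$, over $n\geq1$ sites carrying independent potential values in $[-|\la|,|\la|]$. Suppose that these sites contain $r$ disjoint intervals $[x,x']$ such that the potential has admissible laws at $x$ and $x'$, is nonrandom between them, and $|D(E)|\geq\del$. Then for all unit vectors $u,u'$,
\begin{equation}\label{5.1}
\bbE\|M\|^{-2}\leq\ka^r,\qquad\bbP\{|\langle Mu,u'\rangle|\leq K^{-3n}\}\leq Cn\ka^r .
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi(g)\phi=\phi\circ g^{-1}$ be the unitary representation of $SL_2(\bbR)$ in $L^2(\bbR^2)$. Write
\[
U(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad J_D=\begin{pmatrix}0&-1/D\\D&0\end{pmatrix},\qquad\cC=\{(y_1,y_2):\del|y_1|\leq|y_2|\}.
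\]
For $v$ with an admissible law put $T=\bbE\pi(U(-v))$. Its adjoint is an operator of the same form. We claim that
\begin{equation}\label{5.2}
\|\chi\|_2\leq1\ \text{ and }\ \|T\chi\|_2\to1\quad\text{imply}\quad\|\chi1_\cC\|_2\to0 .
\end{equation}
If $\tilde v$ is an independent copy of $v$, then $\bbE\|\pi(U(v-\tilde v))\chi-\chi\|_2^2=2\|\chi\|_2^2-2\|T\chi\|_2^2\to0$. By (\ref{2.6}) there are $t=t(\chi)$ with $|t|>\del_0$ and $\|\pi(U(t))\chi-\chi\|_2\to0$. The matrix $U(t)$ shifts the ratio $y_1/y_2$ by $t$. So for $q=\lceil3/(\del\del_0)\rceil$ the cones $U(jqt)\cC$, $j\in\bbZ$, meet only at the origin. For any $l$, the norm of $\chi$ on one of the cones with $1\leq j\leq l$ is at most $l^{-1/2}$. Therefore $\|\chi1_\cC\|_2\leq l^{-1/2}+lq\|\pi(U(t))\chi-\chi\|_2$, and (\ref{5.2}) follows.

Consider one of the intervals $[x,x']$, with the values $v,v'$ at its ends. Since $A_x=U(E-v)J_1$, its transfer matrix is $U(E-v')\,\Gamma\,U(E-v)J_1$, where the matrix $\Gamma=J_1M_{(x,x'-1]}$ is nonrandom and has the lower left entry $D=D(E)$. We have $\Gamma=U(\Gamma_{11}/D)J_DU(\Gamma_{22}/D)$. Hence the expectation of the image of this transfer matrix under $\pi$ has the same norm as $T'\pi(J_D)T$, where $T,T'$ correspond to $v,v'$.

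These norms are bounded by some $\ka<1$, uniformly in $|D|\geq\del$. Otherwise there would be a sequence of unit vectors $\phi$ and of numbers $D$ with $\|T'\pi(J_D)T\phi\|_2\to1$. For $\chi=T\phi$ we would have $\|\chi\|_2\to1$ and $\|T^*\chi\|_2\geq\|\chi\|_2^2\to1$. By (\ref{5.2}), applied to $\chi$ and to $\pi(J_D)\chi$, the norm of $\chi$ on $\cC\cup J_D^{-1}\cC$ would tend to zero. But $J_D^{-1}\cC=\{\del|y_2|\leq D^2|y_1|\}$ contains the complement of $\cC$, a contradiction.

By independence, $\bbE\pi(M)$ is a product of contractions, $r$ of which have norm at most $\ka$. Testing it on indicators, we get
\begin{equation}\label{5.3}
\bbE\mes(MS\cap S')\leq\ka^r(\mes S\,\mes S')^{1/2}
\end{equation}
for all bounded Borel sets $S,S'\subset\bbR^2$. If $S=S'$ is the unit disc, then $MS\cap S$ contains the disc of radius $\|M\|^{-1}$. This gives the first bound in (\ref{5.1}).

For the second one put $Q=K^n$. Choose positively oriented orthonormal bases of the source and of the target in which $u$ is the first and $u'$ is the second vector, respectively. The event in question is then $|M_{21}|\leq Q^{-3}$. On this event $M_{11}M_{22}=1+M_{12}M_{21}\in[\frac34,\frac54]$, and so $\frac34Q^{-1}\leq|M_{11}|\leq Q$. If moreover $\tau\leq|M_{11}|<2\tau$, then $M$ maps
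\[
S=[-1,1]\times[-Q^{-2},Q^{-2}]\quad\text{into}\quad S'=[-6\tau,6\tau]\times[-3Q^{-2}/\tau,3Q^{-2}/\tau].
\]
Since $\mes S'=18\mes S$, by (\ref{5.3}) this has probability at most $\sqrt{18}\,\ka^r$. It remains to sum over at most $Cn$ dyadic values of $\tau$.
\end{proof}

The following deterministic lemma allows us to move the energy.

\begin{lemma}\label{lem5.2}
Let $B$ be an interval of integers and suppose that at the energy $E$
\begin{equation}\label{5.4}
\|M_{(x,b]}\|\,\|M_{(a,x]}\|\leq\Theta\|M_{(a,b]}\|\qquad\text{whenever }a\leq x\leq b,\ a<b,\ (a,b]\subset B .
\end{equation}
If $|E'-E|\leq(3K\Theta|B|)^{-1}$, then $\|M_I(E')-M_I(E)\|\leq\frac12\|M_I(E)\|$ for every interval $I\subset B$.
\end{lemma}

\begin{proof}
We use induction on the length of $I=(a,b]$ and the identity
\[
M_I(E')-M_I(E)=\sum_{x\in I}M_{(x,b]}(E')\big(A_x(E')-A_x(E)\big)M_{(a,x-1]}(E).
\]
By the induction hypothesis and (\ref{5.4}), each term has norm at most
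\[
\tfrac32\|M_{(x,b]}(E)\|\,|E'-E|\,K\|M_{(a,x]}(E)\|\leq\|M_I(E)\|/(2|B|).\qedhere
\]
\end{proof}

We return to the multiplicative potential. Let $\ell_N$ be the power of $2$ which lies in $(\frac12N^{1-5\al},N^{1-5\al}]$, and cut each interval $(N,2N]$ into \emph{boxes} of length $\ell_N$. This produces a sequence $1=t_0<t_1<\dots$ of endpoints. Put $g_i=M_{(t_{i-1},t_i]}$ and write $i\sim N$ if $(t_{i-1},t_i]\subset(N,2N]$. Set
\[
\gam=\tfrac14\rho_2\ln(1/\ka),\qquad\Theta_N=\exp(N^{1-10\al}).
\]
Fix $\ve$ with $1/\ve\in\bbN$. Choose $k_0$ so large that Lemma \ref{lem4.2} applies with $k=k_0$ and that $Ck_0\ka^{\rho_2k_0}\leq\ve$, where $C$ is the constant in (\ref{5.1}). Put $h=k_0/\ve$. Let $\Omega_N$ be the event that the conclusions of Lemma \ref{lem4.2} hold. Almost surely it occurs for all large $N$.

An energy $E$ is called \emph{$N$-regular} if at this energy
\begin{align}
&\|g_i\|\geq e^{\gam\ell_N}\quad\text{and}\quad\|g_{i+1}\|\,\|g_i\|\leq\Theta_N\|g_{i+1}g_i\|\qquad\text{for all }i\sim N,\label{5.5}\\
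&\sum_{i\sim N}\ln\|g_i\|\geq\sum_{N<n\leq2N}\Phi_h(n,E)-13\ve N\ln K .\label{5.6}
\end{align}
Let $\cB_N\subset\cI$ be the set of energies which are not $N$-regular. For large $N$ it depends only on the potential in $\Lambda_N$. The squared norms of transfer matrices are polynomials in $E$. So (\ref{5.5}) and (\ref{5.6}) amount to polynomial inequalities whose degrees add up to $O(hN)$, and for large $N$ the set $\cB_N$ has at most $N^2$ components.

\begin{proposition}\label{prop5.3}
Let $N$ be large, let $N^{1-19\al}\leq s\leq N^{1-11\al}$, and let $E$ be an $\cF_N$-measurable random variable with values in $\cI$. Then
\begin{equation}\label{5.7}
\bbP\big(\Omega_N\cap\{\cB_N\cap[E-e^{-s},E+e^{-s}]\neq\emptyset\}\big)\leq e^{-cs}.
\end{equation}
\end{proposition}

\begin{proof}
Write $\ell=\ell_N$ and $k=\lfloor s/(6\ln K)\rfloor\geq N^{1-20\al}$. Fix $i\sim N$ and let $B=(t_{i-1},t_{i+1}]\subset\Lambda_N$. Since $|B|\leq3\ell<N^{1-\al}$, a large prime divides at most one point of $B$.

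Let $\cH$ be generated by all $\xi_p$ except those for which $p$ is the large prime factor of an endpoint of a link contained in $B$. Given $\cH$, the potential at these endpoints consists of independent variables with admissible laws, and at all other points of $B$ it is nonrandom. The energy $E$ is $\cH$-measurable, and so is the richness of any subinterval of $B$. We work conditionally on $\cH$, on the event that all subintervals of $B$ of length at least $N^{1-20\al}$ are rich. This event contains $\Omega_N$.

By the first bound in (\ref{5.1}) and Markov's inequality,
\begin{equation}\label{5.8}
\|g_i\|\geq2e^{\gam\ell}
\end{equation}
except with probability $4e^{2\gam\ell}\ka^{\rho_2\ell}=4e^{-2\gam\ell}$.

Next, let $(x,b]\subset B$ have a rich initial segment $(x,x+l]$, and let $u$ be a vector determined by the sites of $B$ up to $x$. Conditionally on those sites,
\begin{equation}\label{5.9}
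|M_{(x,b]}u|\geq2K^{-5l}\|M_{(x,b]}\|\,|u|\qquad\text{except with probability }Cl\ka^{\rho_2l}.
\end{equation}
To see this, condition also on $M''=M_{(x+l,b]}$ and choose a unit vector $e$ with $|M''^Te|\geq\|M''\|/\sqrt2$. By the second bound in (\ref{5.1}), outside an event of the stated probability
\[
|M_{(x,b]}u|\geq|\langle M_{(x,x+l]}u,M''^Te\rangle|\geq K^{-3l}|u|\,\|M''\|/\sqrt2 .
\]
Since $\|M_{(x,b]}\|\leq K^l\|M''\|$ and $K\geq4$, we arrive at (\ref{5.9}).

We apply (\ref{5.9}) in two ways. First take $l=k$ and let $u$ be the longer column of $M_{(a,x]}$. We find that
\begin{equation}\label{5.10}
\text{(\ref{5.4}) holds with }\Theta=K^{5k}\leq e^{5s/6}
\end{equation}
except with probability $CN^3k\ka^{\rho_2k}$. Here the triples with $b-x<k$ need no argument, since for them (\ref{5.4}) always holds with $\Theta=K^{2k}$.

Second, cut the $i$-th box into blocks $(n,n+h]$ and two end pieces as in the proof of (\ref{3.2}), and follow the image of a fixed unit vector through the box. Call a block successful if the vector $u$ entering it satisfies
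\[
|M_{(n,n+h]}u|\geq K^{-5k_0}\|M_{(n,n+h]}\|\,|u|.
\]
With $K^{-2h}$ in place of $K^{-5k_0}$ this holds for every block. If $(n,n+k_0]$ is rich, then by (\ref{5.9}) the block is successful with probability at least $1-\ve$, given the preceding sites. By Azuma's inequality, at most $2\ve\ell/h$ such blocks are unsuccessful, except with probability $\exp(-\ve^2\ell/(2h))$. Let $q_i$ be the number of points $n$ of the box for which $(n,n+k_0]$ is not rich. We multiply the inequalities for the blocks, take logarithms and average over the $h$ residue classes. This gives
\begin{equation}\label{5.11}
\ln\|g_i\|\geq\sum_{t_{i-1}<n\leq t_i}\Phi_h(n,E)-(9\ve\ell+2q_i+3h)\ln K
\end{equation}
except with probability $h\exp(-\ve^2\ell/(2h))$.

Now remove the conditioning and take a union bound over $i\sim N$. Since $s=o(\ell)$, the statements (\ref{5.8}), (\ref{5.10}) and (\ref{5.11}) hold for all $i\sim N$ on $\Omega_N$, outside an event of probability at most $e^{-cs}$. Suppose that they hold and that $E'\in\cI$, $|E'-E|\leq e^{-s}$. By Lemma \ref{lem5.2}, the passage from $E$ to $E'$ multiplies each of $\|g_i\|$, $\|g_{i+1}\|$, $\|g_{i+1}g_i\|$ by a factor between $\frac12$ and $\frac32$. Hence (\ref{5.5}) holds at $E'$. The same passage changes each $\Phi_h(n,\cdot)$ by $o(1)$, and $\sum_{i\sim N}q_i\leq\ve N$ on $\Omega_N$. Summing (\ref{5.11}) over $i$, we obtain (\ref{5.6}) at $E'$. Thus $E'\notin\cB_N$.
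\end{proof}

\section{Lower bound}\label{sec6}

We first show that an energy which is irregular at one scale is regular on a long range of larger scales. Let $\cE_m\subset\cI$ consist of the endpoints of the components of $\cB_m$ and of the eigenvalues of the restriction of $H$ to $[1,m+\ell_m]$. These eigenvalues will be needed only in Section \ref{sec7}. Put
\[
d_m=\exp(-m^{1-12\al}).
\]

\begin{lemma}\label{lem6.1}
With probability one the following holds for all sufficiently large $m$.
\begin{enumerate}
\item[(a)] $\mes\cB_m\leq d_m$. In particular, $\dist(E,\cE_m)\leq d_m$ for every $E\in\cB_m$.
\item[(b)] Every $E\in\cI$ with $\dist(E,\cE_m)\leq d_m$ is $N$-regular for all $N\in[m^{1+2\al},m^{1+4\al}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply (\ref{5.7}) at the scale $m$ with $s=m^{1-11\al}$ and with nonrandom $E$. Integration in $E$ gives $\bbE(1_{\Omega_m}\mes\cB_m)\leq2E_0\exp(-cm^{1-11\al})$. Now (a) follows from Markov's inequality and the Borel--Cantelli lemma.

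The set $\cE_m$ has at most $3m^2$ points and is determined by the potential in $[1,4m]$. For $N$ as in (b) and large $m$ we have $4m\leq N^{1-\al}$. So the points of $\cE_m$, listed in increasing order, are $\cF_N$-measurable. Apply (\ref{5.7}) to each of them with $s=N^{1-16\al}$. Since $s\leq m^{1-12\al}$, we have $d_m\leq e^{-s}$. Hence the probability that $\Omega_N$ occurs and (b) fails for the pair $(m,N)$ is at most $3m^2\exp(-cN^{1-16\al})$. These bounds are summable over all pairs.
\end{proof}

The boxes are joined by an elementary form of the avalanche principle. Let $g,g'\in SL_2(\bbR)$, let $u$ be a unit vector and $u^\perp=J_1u$. Then
\[
g'g=(g'u)(g^Tu)^T+(g'u^\perp)(g^Tu^\perp)^T,\qquad|g^Tu^\perp|=|g^{-1}u|,
\]
and so $\|g'g\|\leq|g'u|\,\|g\|+\|g'\|\,|g^{-1}u|$. For a nonzero real solution of (\ref{2.1}) put $a_i=|\Psi(t_i)|$, and write $\theta_i=\Theta_N$ if $i\sim N$. Take $g=g_i$, $g'=g_{i+1}$ and $u=\Psi(t_i)/a_i$. If $E$ is $N$-regular and $i\sim N$, then (\ref{5.5}) yields
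\begin{equation}\label{6.1}
a_i\leq\theta_i\Big(\frac{a_{i-1}}{\|g_i\|}+\frac{a_{i+1}}{\|g_{i+1}\|}\Big).
\end{equation}

\begin{lemma}\label{lem6.2}
Let $N_1=t_j$ be a large power of $2$, and let $N_2>N_1$ be a power of $2$ or $\infty$. Suppose that $E$ is $N$-regular for all $N_1\leq N<N_2$. For $N_1<t_q\leq N_2$ put $S_q=\sum_{j<i\leq q}\ln\|g_i\|$. Then
\begin{gather}
S_q\geq\gam(t_q-N_1),\qquad S_q\geq\sum_{N_1<n\leq t_q}\Phi_h(n,E)-C\ve t_q,\label{6.2}\\
\ln\|M_{(N_1,t_q]}\|\geq S_q-Ct_q^{1-5\al}.\label{6.3}
\end{gather}
If $N_2=\infty$, then every nonzero polynomially bounded real solution of (\ref{2.1}) satisfies
\begin{equation}\label{6.4}
\ln|\Psi(t_q)|\leq\ln|\Psi(N_1)|-S_q+Ct_q^{1-5\al}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound in (\ref{6.2}) is contained in (\ref{5.5}). By (\ref{3.2}), the difference between the sum of $\Phi_h$ over the $i$-th box and $\ln\|g_i\|$ is at least $-2h\ln K$. So (\ref{5.6}) implies that these differences, summed over any set of indices $i\sim N$, add up to at most $14\ve N\ln K$. Summation over $N<t_q$ gives the second bound in (\ref{6.2}). Note also that
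\begin{equation}\label{6.5}
\sum_{j<i\leq q}\ln(2\theta_i)\leq C\sum_{N<t_q}N^{5\al}N^{1-10\al}\leq Ct_q^{1-5\al}.
\end{equation}

Since $N_1$ is large, $\|g_i\|>2\theta_i\geq2\theta_{i-1}$ for all boxes in $(N_1,N_2]$. Call an index $i$ \emph{descending} if $a_i\leq2\theta_ia_{i-1}/\|g_i\|$; in this case $a_i<a_{i-1}$. If $i$ is not descending and $t_{i+1}\leq N_2$, then (\ref{6.1}) gives
\begin{equation}\label{6.6}
a_{i+1}>\frac{\|g_{i+1}\|}{2\theta_i}a_i>a_i ,
\end{equation}
so that $i+1$ is not descending either.

Choose a solution with $a_{j+1}\geq\frac12\|g_{j+1}\|a_j$. For this solution $j+1$ is not descending, and so (\ref{6.6}) holds for $j<i<q$. Multiplying these inequalities and using (\ref{6.5}), we get (\ref{6.3}).

If $N_2=\infty$ and some $i>j$ is not descending for a given solution, then by (\ref{6.6}), (\ref{6.5}) and (\ref{5.5}) this solution grows exponentially. Hence for a polynomially bounded solution all $i>j$ are descending, which gives (\ref{6.4}).
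\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We work on the event of probability one on which Lemmas \ref{lem3.2} and \ref{lem6.1} hold. Let $E\in\cI$. We will use the bound $\|\Pi_{t_q}\|\geq K^{-N_1}\|M_{(N_1,t_q]}\|$ and the fact that $\ln\|\Pi_n\|$ varies by $O(n^{1-5\al})$ inside a box.

If $E$ belongs to only finitely many sets $\cB_N$, apply Lemma \ref{lem6.2} with $N_2=\infty$. Together with (\ref{3.1}) and the inequality $L_h\geq L$ it yields
\begin{equation}\label{6.7}
\liminf_{n\to\infty}\frac1n\ln\|\Pi_n(E)\|\geq\max(\gam,L(E)-C\ve).
\end{equation}
Otherwise $E\in\cB_m$ for infinitely many $m$. For each large such $m$, Lemma \ref{lem6.1} allows us to apply Lemma \ref{lem6.2} with $N_1$ and $N_2=t_q$ equal to the smallest and the largest power of $2$ in $[m^{1+2\al},m^{1+4\al}]$. Since $N_1/N_2\to0$, we obtain (\ref{6.7}) with $\limsup$ in place of $\liminf$.

Comparison with (\ref{3.3}) shows that $L\geq\gam$ on $\cI$. The constants $\gam$ and $C$ do not depend on $\ve$. Intersecting the events of probability one over $\ve=1,\frac12,\frac13,\dots$, we obtain (\ref{2.3}) on $\cI$.

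By (\ref{6.7}) and (\ref{3.3}), the limit exists unless, for one of these $\ve$, the energy belongs to infinitely many $\cB_N$. The set of such energies has Hausdorff dimension zero, because for large $N$ the set $\cB_N$ is a union of at most $N^2$ intervals of length at most $d_N$. A fixed energy almost surely lies outside this set, by (\ref{5.7}) and the Borel--Cantelli lemma. Finally, let $E_0\to\infty$ along the integers.
\end{proof}

\section{Eigenfunctions}\label{sec7}

We stay on the same event of probability one. For $E\in\cI$ let $\psi$ be the solution of (\ref{2.1}) with $\psi(0)=0$, $\psi(1)=1$. There is a random $m_0$, independent of $E$, such that for $m\geq m_0$
\begin{equation}\label{7.1}
\max_{n\leq2m}|\Psi(n)|\leq1/d_m\quad\Longrightarrow\quad E\text{ is $N$-regular for all }N\in[m^{1+2\al},m^{1+4\al}].
\end{equation}
By Lemma \ref{lem6.1}(b) it suffices to check that $\dist(E,\cE_m)\leq d_m$. If $E\in\cB_m$, this is Lemma \ref{lem6.1}(a). If $E\notin\cB_m$, apply (\ref{6.1}) at the common endpoint $x=m+\ell_m$ of the first two boxes of $(m,2m]$. For large $m$ it gives
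\[
|\psi(x+1)|\leq2\Theta_me^{-\gam\ell_m}/d_m\leq d_m .
\]
The restriction of $\psi$ to $[1,x]$ has norm at least one, and the restriction of $H-E$ to $[1,x]$ maps it to a vector of norm $|\psi(x+1)|$. So the restriction of $H$ has an eigenvalue within $d_m$ of $E$, and (\ref{7.1}) follows. Increasing $m_0$ if necessary, we may assume that the ranges $[m^{1+2\al},m^{1+4\al}]$ overlap for consecutive powers of two $m\geq m_0$.

\begin{proof}[Proof of Theorem \ref{thmB}]
(i) Suppose that $\psi$ is polynomially bounded. By (\ref{7.1}) the energy $E$ is $N$-regular for all large $N$. Then (\ref{6.4}), (\ref{6.2}) and (\ref{3.1}) give $\limsup\frac1n\ln|\Psi(n)|\leq-L(E)+C\ve$, where $\ve$ can be taken arbitrarily small. On the other hand $1=|\Psi(0)|\leq\|\Pi_n\|\,|\Psi(n)|$, and so $\liminf\frac1n\ln|\Psi(n)|\geq-L(E)$ by (\ref{3.3}). Hence (\ref{2.4}) holds and $E$ is an eigenvalue. In particular, this applies to every eigenfunction of $H$.

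The vector $e_1$ is cyclic for $H$, and the functions $E\mapsto\psi(n)$ are the orthonormal polynomials of its spectral measure. Therefore $\sum_nn^{-2}\psi(n)^2<\infty$ for almost every $E$ with respect to this measure. Thus the measure is carried by the countable set of eigenvalues, and the spectrum is pure point.

(ii) Let $(\varphi_j)$ be an orthonormal basis of real eigenfunctions. Suppose that $|\varphi_j(1)|\geq d_m$ for some large $m$. Then $\psi=\varphi_j/\varphi_j(1)$ satisfies the hypothesis of (\ref{7.1}) at the scale $m$ and at all larger scales. So the eigenvalue is $N$-regular for all $N\geq N_1$, where $N_1\leq2m^{1+2\al}$ is the first power of $2$ not less than $m^{1+2\al}$. By (\ref{6.4}) and the first bound in (\ref{6.2}),
\[
|\varphi_j(n)|\leq e^{-\gam n/3}\qquad\text{for all }n\geq4m^{1+2\al}.
\]

Put $b=1-15\al$ and $\cJ_n=\{j:|\varphi_j(1)|\geq\exp(-n^b)\}$. For large $n$, the largest $m$ with $4m^{1+2\al}\leq n$ satisfies $m^{1-12\al}\geq n^b$. Consequently
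\begin{equation}\label{7.2}
|\varphi_j(l)|\leq e^{-\gam l/3}\qquad\text{for }j\in\cJ_n,\ l\geq n .
\end{equation}
In particular, each of these eigenfunctions has at least half of its squared norm in $[1,n]$. Since $\sum_j\varphi_j(l)^2=1$ for every $l$, we conclude that $|\cJ_n|\leq2n$. No eigenfunction vanishes at $1$, so the increasing sets $\cJ_l$ exhaust all indices. Splitting the sum into $\cJ_n$ and the sets $\cJ_{l+1}\setminus\cJ_l$, $l\geq n$, we obtain for large $n$
\[
\sum_j|\varphi_j(1)\varphi_j(n)|\leq2ne^{-\gam n/3}+\sum_{l\geq n}2(l+1)\exp(-l^b)\leq\exp(-n^b/2).
\]
Since $|\varphi_j(a)|\leq K^a|\varphi_j(1)|$, the eigenfunction expansion of $e^{-itH}$ gives (\ref{2.5}) for every $\beta<b$. Letting $\al\to0$ along a sequence completes the proof.
\end{proof}

\begin{remark}
The probability that $\xi_p=-1$ may be arbitrarily close to one. Hence for every $\del'>0$ there are multiplicative functions $f$ with $|f|=\mu^2$ which agree with $\mu$ outside a set of primes of relative density less than $\del'$ and for which (\ref{2.3})--(\ref{2.5}) hold. The same is true of the Liouville function in the completely multiplicative case. The M\"obius and Liouville functions themselves are not covered, since (\ref{2.6}) is used both in Lemma \ref{lem4.2} and in Lemma \ref{lem5.1}.
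\end{remark}

\end{document}
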